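\documentclass{amsart}
\usepackage{fullpage,amssymb}

\title{Scaling limits of elliptic biorthogonal ensembles and lozenge tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We determine the large scale behaviour of random lozenge tilings with the elliptic weights of Borodin, Gorin and Rains. On a hexagon, the horizontal sections of these tilings are the ensembles of the discrete elliptic hypergeometric biorthogonal functions. Each point of the hexagon corresponds to a line meeting a real plane cubic in three real points, and the six sides determine a conic. We prove that the tiling is frozen where the line meets the conic in real points. Elsewhere it converges locally to a Gibbs measure, whose slope is read off from the complex points of intersection. For a trapezoid with $d$ blocks of dents the conic is replaced by a rational curve of degree $d$, and we show that the height increments have the moments of the Gaussian free field on half of this curve. Such results were previously available only at the $q$-Racah level and below.
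\end{abstract}

\maketitle

The elliptic hypergeometric biorthogonal functions of Spiridonov and Zhedanov \cite{SZ}, \cite{S} lie above the classical families of orthogonal polynomials, and they admit two kinds of limits. One can fix the degree and let the nome $p$ tend to zero. Van de Bult and Rains \cite{vdBR} classified these limits and found 38 biorthogonal systems, including the whole $q$-Askey scheme. One can also fix the elliptic curve and let the degree grow together with the support of the discrete measure. This article is about limits of the second kind.

For the classical discrete families such limits describe random tilings. A horizontal section of a uniformly random lozenge tiling of a hexagon is a Hahn ensemble \cite{J}. The tiling is frozen outside the inscribed ellipse \cite{CLP}, and the local statistics inside it follow from the asymptotics of the Hahn ensemble \cite{G}. Borodin, Gorin and Rains \cite{BGR} lifted this model to the elliptic level; related weights on lattice paths are due to Schlosser \cite{Sc}. Betea \cite{Be} showed that the sections are then determinantal processes, with a kernel built from the elliptic biorthogonal functions.

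The asymptotic theory stopped below the elliptic level. For the $q$-Racah degeneration, the local statistics and the frozen boundary of the hexagon were found in \cite{BGR}. Laws of large numbers and Gaussian fluctuations were obtained by Dimitrov and Knizel \cite{DK} and by Duits, Duse and Liu \cite{DDL}, and for trapezoids by Gorin and Huang \cite{GH}. For elliptic weights there are the simulations of \cite{Be}, which suggest new kinds of arctic boundaries. To our knowledge neither the arctic curve nor the local limit had been determined.

The answer turns out to be projective geometry. Embed the elliptic curve as a plane cubic. The parameters of the weights at a point $v$ of the domain are three collinear points of the cubic, so $v$ is a line $\ell(v)$. Along a side of the hexagon one of the three points stays fixed, and the six points so obtained lie on a conic $Q$. If $\ell(v)$ meets $Q$ in real points, the tiling is frozen near $v$. If it meets $Q$ in a non-real point, then the three kinds of lozenges occur with densities equal to the harmonic measures, seen from that point, of the three arcs into which the cubic cuts $\ell(v)$. In particular \emph{the arctic curve is a conic in the dual plane}. We prove this, with convergence of all local statistics and of the height function, whenever the weights do not vanish on the closed hexagon (Theorem \ref{thmhex}). For polygons cut from a trapezoid on which the weights do not vanish, we prove the same with a rational curve of higher degree (Theorem \ref{thmmain}) and identify the fluctuations (Theorem \ref{thmgff}). The fluctuation result concerns joint moments of horizontal increments. We do not consider edge statistics or arbitrary domains.

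The proofs do not use asymptotics of elliptic hypergeometric series. Projecting the cubic from one of its points turns the weights into differences of three sequences of numbers, as in Kenyon's isoradial dimer models \cite{K3}. If we project from the point which belongs to the top side, two of the three sequences coincide. This allows us to invert the Kasteleyn matrix exactly, by a double contour integral of a rational function. For uniform tilings such a formula is due to Petrov \cite{P1}, and for the Aztec diamond with inhomogeneous weights there is one by Boutillier and de Tili\`ere \cite{BdT}. The use of crossing contours comes from \cite{ORe}, the counting of critical points from \cite{P1} and \cite{DM}, and the computation of moments from \cite{K2}, \cite{BF} and \cite{P2}. Algebraic arctic curves for uniform and volume weights are the subject of \cite{KO}. The appearance of a plane cubic is in keeping with the noncommutative geometry of \cite{O} and \cite{ORa}, which we do not use.

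Section \ref{secnot} fixes the notation and the weights, and Section \ref{seckernel} contains the exact formula. In Section \ref{seccrit} we locate the critical points of its integrand and relate them to the curve $Q$. The limits are taken in Section \ref{seclim}, and the fluctuations are the subject of Section \ref{secgff}. Section \ref{sechex} treats the hexagon in full. We end with the consequences for the biorthogonal ensembles and their degenerations.

\section{Notation and elliptic weights}\label{secnot}

Let $p=e^{2\pi i\tau}$ be real, with $0<|p|<1$, and set
\[
\theta(x;p)=\prod_{r\ge0}(1-p^rx)(1-p^{r+1}/x),\qquad [u]=e^{-\pi iu}\theta(e^{2\pi iu};p).
\]
The function $[u]$ is odd and entire, with simple zeros on $\ZZ+\tau\ZZ$. The real points of $E=\mathbb C/(\ZZ+\tau\ZZ)$ are the circle $\RR/\ZZ$ and, if $p>0$, a second circle $\frac\tau2+\RR/\ZZ$. The map $P(u)=(1:\wp(u):\wp'(u))$ embeds $E$ as a real plane cubic, and three points are collinear when their sum vanishes. After multiplication by $[u]^{3d}$, a form of degree $d$ pulls back to a multiple of a product $\prod_{j=1}^{3d}[u-v_j]$ with $\sum_jv_j=0$. We write $\HH$ for the upper half plane.

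Number the horizontal lines of the triangular lattice by $m=0,1,\ldots$ from top to bottom. Let $(a,m)$ be the unit segment of line $m$ whose midpoint has abscissa $a+m/2$. The triangle $w(a,m)$ just above it is white, and the triangle $b(a,m)$ just below it is black. The triangle $w(a,m)$ forms a lozenge with each of
\[
b(a+1,m-1),\qquad b(a,m-1),\qquad b(a,m).
\]
We say these lozenges have type $1$, $2$ and $3$, and we call those of type $3$ vertical.

Choose a set $\cD\subset\{0,\ldots,L\}$ of $N$ \emph{dents}. The trapezoid consists of the triangles between lines $0$ and $N$ with $0\le a\le L-m$, except for the $b(y,0)$ with $y\in\cD$. In any tiling, line $m\geq 1$ is crossed by $N-m$ vertical lozenges, and those on consecutive lines interlace.

We let a mesh $\epsilon$ tend to zero and use the coordinates $v=(s,t)=(\epsilon a,\epsilon m)$. We assume that $\epsilon L\to l$, that $\epsilon N\to n$ with $0<n<l$, and that $\epsilon\sum_{y\in\cD}\delta_{\epsilon y}$ converges weakly to a measure $\rho(s)\,ds$. The limiting trapezoid is
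\[
\cT=\{(s,t)~|~0\le t\le n,\ 0\le s\le l-t\}.
\]
In the \emph{polygonal case}, $\cD$ consists of $d\ge2$ blocks of consecutive integers, which converge to intervals $[r_j,r_j']$ with $0=r_1<r_1'<\cdots<r_d<r_d'=l$. Below each block a triangle is then forced to be filled with vertical lozenges. Removing these triangles from $\cT$ leaves a polygon $\cP$. For $d=2$ this is a general hexagon.

Finally choose $\kappa_1,\kappa_2,\kappa_3\in\mathbb C$ with sum zero which represent real points of $E$. They may depend on $\epsilon$, provided they converge. Put
\[
u_1(s)=\kappa_1+s,\qquad u_2(s)=\kappa_2-s,\qquad u_3(t)=\kappa_3+t.
\]
To $v=(s,t)$ we attach the three points $u_1=u_1(s)$, $u_2=u_2(s+t)$ and $u_3=u_3(t)$. Their sum is zero, so they lie on a real line $\ell(v)$.

\begin{definition}
A lozenge of type $i$ has weight $|[u_j-u_k]|$, where $\{i,j,k\}=\{1,2,3\}$ and the three points are those of its white triangle. The probability of a tiling is proportional to the product of the weights of its lozenges.
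\end{definition}

Adding a cube to the corresponding plane partition multiplies the weight by the modulus of an expression
\[
q^3\prod_{i=1}^3\frac{\theta(U_i/q;p)}{\theta(qU_i;p)},\qquad U_1U_2U_3=1,\quad q=e^{\pm2\pi i\epsilon},
\]
where the $U_i$ are the values of $e^{2\pi i(u_j-u_k)}$ at that cube. These are the elliptic weights of \cite{BGR}. The version with real $q$ arises by a modular transformation.

Until Section \ref{sechex} we assume that the weights do not vanish on the trapezoid:
\begin{equation}\label{eqP}
\text{$u_1$, $u_2$ and $u_3$ are distinct points of $E$ for every $v\in\cT$.}
\end{equation}

\section{The inverse Kasteleyn matrix}\label{seckernel}

Write $O=P(\kappa_3)$ and $u^*=-\kappa_3-u$, so that $O$, $P(u)$ and $P(u^*)$ are collinear. Two independent real linear forms $g_0,g_1$ vanishing at $O$ pull back to $[u-\kappa_3]D_0(u)$ and $[u-\kappa_3]D_1(u)$, with $D_j(u^*)=D_j(u)$. The function $X=D_1/D_0$ is the projection from $O$. It is real on real points, and comparing zeros gives a constant $C\neq0$ with
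\begin{equation}\label{eqX}
X(u)-X(u')=C\,\frac{[u-u'][u+u'+\kappa_3]}{D_0(u)D_0(u')}.
\end{equation}
The reason for projecting from $O$ is that $u_2(s)=u_1(s)^*$. We can thus define
\[
x(s)=X(u_1(s))=X(u_2(s)),\qquad c(t)=X(u_3(t)),\qquad x_i=x(\epsilon i),\qquad c_k=c(\epsilon k).
\]
Let $K$ be the square matrix, indexed by the white and black triangles of the trapezoid, whose non-zero entries in the row of $w=w(a,m)$ are
\[
K(w,b(a+1,m-1))=c_m-x_{a+m},\qquad K(w,b(a,m-1))=x_a-c_m,\qquad K(w,b(a,m))=x_{a+m}-x_a.
\]

\begin{lemma}\label{lemproj}
We can choose $g_0$ and $g_1$ so that $x$ is finite with $x'>0$ on $[0,l]$, and $x(l)<c(t)<\infty$ on $[0,n]$. The lozenge weights $|K(w,b)|$ define the same probability measure as the elliptic weights.
\end{lemma}
\begin{proof}
Two of the three points lie on the same real circle, and they move relative to each other with speed at least $1$ along the top side. So \eqref{eqP} implies $l<1$. If $x(s)=x(s')$ with $s\ne s'$, then $u_1(s)=u_2(s')$, and hence $u_1=u_2$ at the point $(\frac{s+s'}2,0)$. Likewise $x'(s)=0$ means $u_1(s)=u_2(s)$. Thus $x$ embeds $[0,l]$ in the real projective line, and by \eqref{eqP} the image avoids $c(0)$.

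Next, $c(t)=x(0)$ would give $u_3(t)=u_1(0)$ or $u_3(0)=u_2(t)$. Similarly $c(t)=x(l)$ would give $u_3(t)=u_2(l)$ or $u_3(0)=u_1(l-t)$. All four are excluded by \eqref{eqP}. So $c$ stays in the complementary arc, and a real M\"obius transformation gives the first claim.

By \eqref{eqX}, the entry of $K$ for a lozenge of type $i$ has the same modulus as
\[
[u_j-u_k]\cdot\frac{C}{D_0(u_1)D_0(u_2)D_0(u_3)}\cdot[\kappa_3-u_i]D_0(u_i).
\]
The second factor depends only on the white triangle. The third depends only on the lattice line which bisects the lozenge, and the number of lozenges bisected by a given line is the same in all tilings. So both contribute a constant.
\end{proof}

The entries of $K$ have a constant sign for each type. By Kenyon's theorem \cite{K1}, the probability that the tiling contains given lozenges $(w_1,b_1),\ldots,(w_k,b_k)$ is therefore
\begin{equation}\label{eqkenyon}
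\det\big(K(w_i,b_i)K^{-1}(b_i,w_j)\big)_{1\le i,j\le k}.
\end{equation}

We write $(a_b,m_b)$ and $(a_w,m_w)$ for the coordinates of a black triangle $b$ and a white triangle $w$. Let $Y(W)=\prod_{y\in\cD}(W-x_y)$, and define
\[
\Phi_b(W)=\frac{Y(W)}{\prod_{i=a_b}^{a_b+m_b}(W-x_i)\prod_{k=m_b+1}^N(W-c_k)},\qquad
\Psi_w(Z)=\frac{\prod_{i=a_w+1}^{a_w+m_w-1}(Z-x_i)\prod_{k=m_w+1}^N(Z-c_k)}{Y(Z)}.
\]
Both have degree $-1$. We call the poles $x_i$ of $\Phi_b$ \emph{inner} and its poles $c_k$ \emph{outer}. We call $x_i$ a \emph{left node} of $w$ if $i\le a_w$, and a \emph{right node} if $i\ge a_w+m_w$. Below, a Jordan curve on the Riemann sphere comes with a chosen inside and is oriented as its boundary. All integrands are regular at infinity.

\begin{proposition}\label{propkernel}
Let $\Gamma$ be a Jordan curve with the inner poles of $\Phi_b$ inside and the outer poles outside. Let $\Gamma'$ be one with the right nodes of $w$ inside and the left nodes outside. Suppose the two curves are transversal. Then
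\begin{equation}\label{eqkernel}
K^{-1}(b,w)=\frac1{(2\pi i)^2}\oint_{\Gamma'}\oint_\Gamma\frac{\Phi_b(W)\Psi_w(Z)}{W-Z}\,dW\,dZ
+\frac1{2\pi i}\oint_{\Gamma'}\big(1_{\{m_b\ge m_w\}}-1_{\{Z\text{ inside }\Gamma\}}\big)\Phi_b(Z)\Psi_w(Z)\,dZ.
\end{equation}
\end{proposition}
\begin{proof}
By continuity we may take the $x_i$ and $c_k$ to be distinct complex numbers. Let $\Phi_b^\circ$ be the sum of the principal parts of $\Phi_b$ at its inner poles, and define
\[
G(b,w)=\sum_{\text{right nodes of }w}\Res\,\big(1_{\{m_b\ge m_w\}}\Phi_b-\Phi_b^\circ\big)\Psi_w.
\]
This also makes sense for the black triangles just outside the trapezoid, and it vanishes there. Indeed, for a dent we have $\Phi_b^\circ=0$ and $m_b=0<m_w$. For $m_b=N$ we have $\Phi_b^\circ=\Phi_b$ and $m_b\ge m_w$. So in computing $KG$ we may sum over all three neighbours $b$ of a white triangle $w'$.

The identity
\[
(\beta-\alpha)(W-\gamma)+(\alpha-\gamma)(W-\beta)+(\gamma-\beta)(W-\alpha)=0
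\]
shows that $\sum_bK(w',b)\Phi_b=0$. Taking principal parts gives the same for $\Phi_b^\circ$. Hence $(KG)(w',w)=0$ unless $w=w(a,m)$ and $w'=w(a',m)$ have the same $m$. In that case it equals the sum of the residues at the right nodes of
\[
(x_{a'+m}-x_{a'})\,\frac{\prod_{i=a+1}^{a+m-1}(Z-x_i)}{\prod_{i=a'}^{a'+m}(Z-x_i)}.
\]
If $a'<a$, no pole is a right node. If $a'>a$, all poles are right nodes, and the sum vanishes because the degree is $-2$. If $a'=a$, the sum is $1$. Thus $G=K^{-1}$.

The function whose residues define $G$ has poles only at left and right nodes, so $G$ is its integral over $\Gamma'$, divided by $2\pi i$. It remains to insert
\[
-\Phi_b^\circ(Z)=\frac1{2\pi i}\oint_\Gamma\frac{\Phi_b(W)}{W-Z}\,dW-1_{\{Z\text{ inside }\Gamma\}}\Phi_b(Z).\qedhere
\]
\end{proof}

\section{Critical points}\label{seccrit}

For $v=(s,t)$ write $\alpha=x(s)$, $\beta=x(s+t)$ and $\gamma=c(t)$. The zeros minus the poles of $\Phi_b$ are described in the limit by the measure
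\[
\nu_v=x_*\big((\rho-1_{[s,s+t]})\,ds\big)-c_*\big(1_{[t,n]}\,dt\big),
\]
which has total mass zero. It is alternately non-negative and non-positive on the four consecutive intervals
\[
J_1=[x(0),\alpha),\qquad J_2=(\alpha,\beta),\qquad J_3=(\beta,x(l)],\qquad J_4=c([t,n]).
\]
We set
\[
U_v(W)=\int\log|W-\xi|\,d\nu_v(\xi),\qquad f_v(W)=\int\frac{d\nu_v(\xi)}{W-\xi}.
\]
Since $x$ and $c$ are real analytic and not constant, $U_v$ is continuous on the sphere. Its critical points off $\supp\nu_v$ are the zeros of $f_v\,dW$. We note that
\begin{equation}\label{eqderiv}
\partial_sf_v=\frac1{W-\alpha}-\frac1{W-\beta},\qquad \partial_tf_v=\frac1{W-\gamma}-\frac1{W-\beta}.
\end{equation}

If $b\to v$, then $\epsilon\log|\Phi_b|\to U_v$ and $\epsilon\Phi_b'/\Phi_b\to f_v$, locally uniformly off the real axis. As the logarithm is upper semicontinuous, we also have
\begin{equation}\label{eqbound}
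\epsilon\log|\Phi_b|\le U_v+o(1)
\end{equation}
uniformly on any compact set from which the poles of $\Phi_b$ stay away. If $w\to v'$, the same holds for $\Psi_w$ with $-U_{v'}$, and for $\Phi_b\Psi_w$ with $U_v-U_{v'}$.

In the next two lemmas $\nu=\nu^+-\nu^-$ is any non-zero measure of the form $\nu_v$ or $\nu_v-\nu_{v'}$, and $U$ and $f$ are its potential and its Cauchy transform.

\begin{lemma}\label{lemsigns}
If $\nu$ changes sign $2k$ times around the real projective line, then $f$ has at most $k-1$ zeros in $\HH$, counted with multiplicity.
\end{lemma}
\begin{proof}
By Hurwitz's theorem we may replace $\nu$ by $M$ atoms of total mass zero with the same sign pattern. The differential $f\,dW$ then has $M-2$ zeros on the sphere. There is a real one between any two neighbouring atoms of equal sign, which accounts for $M-2k$ of them.
\end{proof}

\begin{lemma}\label{lempath}
Suppose $\im\xi\ge0$ and $U(\xi)<T$. Then $\xi$ can be joined to a point of $\supp\nu^+$, outside any given finite set, by a polygonal path on which $U<T$ and which lies in $\HH$ apart from its ends. The same holds with $U>T$ and $\nu^-$.
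\end{lemma}
\begin{proof}
Let $\Omega$ be the component of $\{U<T\}$ on the sphere which contains $\xi$. If $\nu^+(\Omega)=0$, then $U$ is superharmonic in $\Omega$ and equals $T$ on its non-empty boundary. This contradicts the minimum principle. Since $\nu^+$ has no atoms, $\Omega$ thus contains infinitely many points of its support. As $U(\overline W)=U(W)$, a path to one of them can be folded into the closed upper half plane and pushed off the axis.
\end{proof}

By Lemma \ref{lemsigns}, $f_v$ has at most one zero in $\HH$, and such a zero is simple. We call $v$ \emph{liquid} if this zero exists, and denote it by $\zeta(v)$. The liquid points form an open set $\cL$.

\begin{lemma}\label{lemcontours}
Let $v\in\cL$ and $\zeta=\zeta(v)$. There are Jordan curves $\Gamma$ and $\Gamma'$, symmetric in the real axis and meeting only at $\zeta$ and $\overline\zeta$, with the following properties.
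\begin{itemize}
\item $\Gamma$ crosses the axis once in $J_1$ and once in $J_3$, and $U_v<U_v(\zeta)$ on $\Gamma\setminus\{\zeta,\overline\zeta\}$.
\item $\Gamma'$ crosses the axis once in $J_2$ and once in $J_4$, and $U_v>U_v(\zeta)$ on $\Gamma'\setminus\{\zeta,\overline\zeta\}$.
\end{itemize}
\end{lemma}
\begin{proof}
At $\zeta$ there are two descending and two ascending sectors. Lemma \ref{lempath} continues the descending directions to $\supp\nu_v^+$ and the ascending ones to $\supp\nu_v^-$. A descending path cannot meet an ascending one. Two paths of the same kind cannot meet either, since they would cut off one of the other two from the axis. So the four endpoints alternate between the two supports, and there is one in each $J_k$. Now add the mirror images.
\end{proof}

For the rest of this section we consider the polygonal case. We call an interior point $v$ of $\cP$ \emph{generic} if $s$ and $s+t$ differ from all $r_j$ and $r_j'$, and the real zeros of $f_v\,dW$ off $\supp\nu_v$ are finite, simple, and not branch values of $X$. Since $\partial_sf_v\ne0$, Sard's theorem shows that almost every point is generic. The support of $\nu_v$ then consists of $d+2$ disjoint intervals. On each of them the density has one sign and is bounded away from zero. We call the complementary arcs \emph{gaps}.

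\begin{lemma}\label{lemcount}
For generic $v$, the function $f_v$ has exactly $d$ zeros off $\supp\nu_v$. If $v$ is not liquid, one of them is a \emph{real saddle}, that is, either a local minimum of $U_v|_\RR$ in a gap next to a positive interval, or a local maximum in a gap between two negative intervals.
\end{lemma}
\begin{proof}
Consider a positive interval. Its contribution to $\im f_v(W)/\im W$ is $-\int|W-\xi|^{-2}d\nu_v$, which tends to $-\infty$ as $W$ approaches the interval. The other contributions stay bounded. On the axis, $f_v$ tends to $+\infty$ at the right end and to $-\infty$ at the left end. So $f_v$ has winding number $-1$ around the interval, just like a simple pole. The same holds for a negative interval. Hence $f_v\,dW$ has $(d+2)-2=d$ zeros.

Four gaps separate intervals of opposite signs, and each of these contains an even number of zeros. Each of the other $d-2$ gaps contains an odd number. If all zeros are real, then either a gap of the first kind contains two zeros, or a gap of the second kind contains three. In the first case we take the local minimum, and in the second case the middle zero.
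\end{proof}

We now identify these zeros geometrically. Put
\[
T(u)=[u-u_3(n)]\prod_{j=1}^d[u-u_1(r_j)]\,[u-u_2(r_j')].
\]
Its $2d+1$ zeros are the points of $E$ which stay fixed along the sides of $\cP$ other than those on the top line. Their images under $X$ are distinct.

\begin{proposition}\label{propcurve}
There is a unique plane curve $Q$ of degree $d$ which has multiplicity $d-1$ at $O$ and passes through the zeros of $T$. It is real and irreducible, and projection from $O$ parametrizes it by a map $W\mapsto R(W)$. For $v$ in the interior of $\cP$, the non-real zeros of $f_v$ are exactly the non-real $W$ with $R(W)\in\ell(v)$.
\end{proposition}
\begin{proof}
Complete $g_0,g_1$ to real coordinates $g_0,g_1,g_2$. The forms of degree $d$ with multiplicity at least $d-1$ at $O$ are $A(g_0,g_1)+g_2B(g_0,g_1)$, and they form a space of dimension $2d+1$. None of them is a non-zero multiple of the cubic, as such a multiple has multiplicity at most $d-2$ at $O$. Pulling back and dividing by $[u-\kappa_3]^{d-1}$ therefore maps this space isomorphically onto a space of theta functions with $2d+1$ zeros, of sum $-(d-1)\kappa_3$. Since $\sum_j(r_j'-r_j)=n$, the function $T$ lies in that space. This gives $Q$, and it is real by uniqueness.

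On the line $g_1=Wg_0$, the form equals $g_0^{d-1}\lambda_W$ with $\lambda_W=A(1,W)g_0+B(1,W)g_2$. If $\lambda_W$ vanished identically, two zeros of $T$ would have the same image $W$. So $Q$ contains no line through $O$, and it is irreducible of the stated multiplicity. We let $R(W)$ be the zero of $\lambda_W$. If $W=X(w)$, the line passes through $P(w)$ and $P(w^*)$, where $\lambda_W$ takes the values $T(w)/D_0(w)^{d-1}$ and $T(w^*)/D_0(w)^{d-1}$. The line $\ell(v)$ is given by $\ell(u)=[u-u_1][u-u_2][u-u_3]$. So for $w\ne w^*$,
\begin{equation}\label{eqincidence}
R(W)\in\ell(v)\iff\ell(w)T(w^*)=\ell(w^*)T(w).
\end{equation}

On the other hand let $\Lambda(u)=[w-u]/[w^*-u]$, so that $\Lambda(u^*)=1/\Lambda(u)$. Comparing poles in $u$ shows that
\[
\frac{X'(w)}{X(w)-X(u)}+\frac{\Lambda'(u)}{\Lambda(u)}
\]
does not depend on $u$. We integrate this over the segments which make up $\nu_v$. The constant drops out because the total mass is zero, and we obtain
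\[
\exp\big(-X'(w)f_v(X(w))\big)
=\frac{\Lambda(u_1(s))\,\Lambda(u_2(s+t))\,\Lambda(u_3(t))}{\Lambda(u_3(n))\prod_j\Lambda(u_1(r_j))\Lambda(u_2(r_j'))}
=\frac{\ell(w)T(w^*)}{\ell(w^*)T(w)}.
\]
By \eqref{eqincidence}, every zero $W$ of $f_v$ which is not a branch value of $X$ satisfies $R(W)\in\ell(v)$.

The line $\ell(v)$ misses $O$, because $\alpha$, $\beta$ and $\gamma$ are distinct. So $R(W)\in\ell(v)$ is a polynomial equation for $W$ of degree at most $d$. For almost every $v$, Lemma \ref{lemcount} supplies $d$ distinct solutions, and these are then all of them. For the remaining $v$, the statement about non-real zeros follows from Hurwitz's theorem.
\end{proof}

\section{Limits of the tilings}\label{seclim}

The next proposition holds for arbitrary dents at liquid points. In the polygonal case it also holds at generic points which are not liquid.

\begin{proposition}\label{proplocal}
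Let $\zeta$ be $\zeta(v)$ if $v$ is liquid, and a real saddle otherwise. If $b$ and $w$ converge to $v$ with fixed relative position, then
\begin{equation}\label{eqlocal}
K^{-1}(b,w)\to\frac1{2\pi i}\int_{\overline\zeta}^{\zeta}(Z-\alpha)^{a_b-a_w-1}(Z-\beta)^{a_w+m_w-a_b-m_b-1}(Z-\gamma)^{m_b-m_w}\,dZ.
\end{equation}
The path crosses the axis once, in $(\alpha,\beta)$ if $m_b<m_w$ and to the right of $\beta$ otherwise. For real $\zeta$ it runs from $\zeta-i0$ to $\zeta+i0$.
\end{proposition}
\begin{proof}
The product $\Phi_b\Psi_w$ converges to the integrand of \eqref{eqlocal}.

Suppose first that $v$ is liquid, and use the curves of Lemma \ref{lemcontours} in \eqref{eqkernel}. The part of $\Gamma'$ inside $\Gamma$ runs from $\zeta$ to $\overline\zeta$ through $J_2$, and the rest runs back through $J_4$. So the single integral converges to \eqref{eqlocal}. We must show that the double integral tends to zero.

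Near $\zeta$ the function $\Phi_b$ has a critical point $\zeta_\epsilon\to\zeta$. There is a holomorphic coordinate $y$, which converges as $\epsilon\to0$, such that $\Phi_b=\Phi_b(\zeta_\epsilon)e^{-y^2/\epsilon}$. We adjust $\Gamma$ and $\Gamma'$ in a small disc to follow the real and imaginary $y$-axes, and do the same at $\overline\zeta$. In these discs $\Psi_w=O(1/\Phi_b)$. If both variables are in the same disc, the contribution is therefore bounded by a constant times
\[
\iint\frac{e^{-(y_1^2+y_2^2)/\epsilon}}{\sqrt{y_1^2+y_2^2}}\,dy_1\,dy_2=O(\sqrt\epsilon).
\]
If they are in different discs, it is $O(\epsilon)$. The remainder is exponentially small by \eqref{eqbound}.

Now let $\zeta$ be a real saddle which is a local minimum. Then $U_v>U_v(\zeta)$ at nearby real points $\xi_-<\zeta<\xi_+$, and $U_v<U_v(\zeta)$ just above $\zeta$. Lemma \ref{lempath} continues the vertical direction to a point of $\supp\nu_v^+$. With its mirror image this path gives a curve $\Gamma$ on which $U_v\le U_v(\zeta)$. The lemma also gives paths from $\xi_\pm$ to $\supp\nu_v^-$ on which $U_v>U_v(\zeta)$. They lie on opposite sides of $\Gamma$. The real points of $\Gamma$ lie outside the convex hulls of the parts of $\supp\nu_v^-$ in $J_2$ and in $J_4$. So one path ends in $J_2$ and the other in $J_4$, and $\Gamma$ separates the inner poles from the outer ones.

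Join these two paths by a horizontal segment at a small height $\eta$, and add the mirror image to obtain $\Gamma'$. Apply \eqref{eqkernel} and let $\eta\to0$ for fixed $\epsilon$. In the double integral the segment cancels against its mirror image, and what remains is exponentially small by \eqref{eqbound}. The single integral again converges to \eqref{eqlocal}.

For a local maximum we exchange the roles of the two curves. Then $\Gamma'$ passes through $\zeta\in J_2$ and separates two points of $\supp\nu_v^+$. Hence its other real point lies in $J_4$, and those two points lie in $J_1$ and $J_3$.
\end{proof}

We recall that a translation invariant ergodic Gibbs measure on lozenge tilings is determined by its three densities \cite{KOS}. Its vertical lozenges form the determinantal process with the incomplete beta kernel of \cite{ORe}.

Let $H(v)$ be the number of vertical lozenges to the left of $v$ on its horizontal line. The real points of the projective line $\ell(v)$ form a circle in the sphere of its complex points, and $P(u_1)$, $P(u_2)$, $P(u_3)$ cut this circle into three arcs.

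\begin{theorem}\label{thmmain}
Consider the polygonal case, assume \eqref{eqP}, and let $Q$ be the curve of Proposition \ref{propcurve}. Let $v$ be an interior point of $\cP$.
\begin{itemize}
\item[(i)] If $\ell(v)$ meets $Q$ in a non-real point, this point is unique up to conjugation. The tiling near $v$ then converges to the translation invariant ergodic Gibbs measure in which lozenges of type $i$ have density $\pi_i(v)$. Here $\pi_i(v)$ is the harmonic measure, seen from that point, of the arc of $\ell(v)$ opposite to $P(u_i)$.
\item[(ii)] For almost every $v$ such that $\ell(v)$ meets $Q$ only in real points, the tiling near $v$ converges to a tiling by lozenges of one type. We set $\pi_i(v)=1$ for this type and $\pi_i(v)=0$ for the others.
\item[(iii)] The function $\epsilon H$ converges, uniformly and in probability, to the Lipschitz function which equals $\int_0^s\pi_3(s',t)\,ds'$ for almost every $t$. Here $\pi_3=1$ on the forced triangles.
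\end{itemize}
In particular, if we regard $v$ as the point $\ell(v)$ of the dual plane, the boundary of the liquid region inside $\cP$ lies on the dual curve of $Q$.
\end{theorem}
\begin{proof}
By Proposition \ref{propcurve} the points in (i) are exactly the liquid ones, and the point of intersection is $R(\zeta(v))$. Substitute
\[
\xi=\frac{(Z-\alpha)(\gamma-\beta)}{(Z-\beta)(\gamma-\alpha)}
\]
in \eqref{eqlocal}. Up to factors which cancel in \eqref{eqkenyon}, the kernel of the vertical lozenges becomes
\[
\frac1{2\pi i}\int_{\overline{\xi_0}}^{\xi_0}\xi^{a_b-a_w-1}(1-\xi)^{m_b-m_w}\,d\xi,
\]
where $\xi_0\in\HH$ is the image of $\overline\zeta$. The path crosses the negative axis if $m_b<m_w$, and the positive axis otherwise. This is the incomplete beta kernel.

For a single lozenge of type $3$, $2$ or $1$, the limit of $K(w,b)\Phi_b\Psi_w$ is respectively
\[
\frac1{Z-\beta}-\frac1{Z-\alpha},\qquad\frac1{Z-\alpha}-\frac1{Z-\gamma},\qquad\frac1{Z-\gamma}-\frac1{Z-\beta}.
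\]
Integrating as in \eqref{eqlocal} gives the harmonic measures from $\zeta$ of $(\alpha,\beta)$, of the complement of $[\alpha,\gamma]$, and of $(\beta,\gamma)$. Projection from $O$ identifies these with the three arcs of $\ell(v)$. This proves (i). For a real saddle the same integrals equal $1$ for the arc containing $\zeta$ and $0$ for the other two, which proves (ii).

For almost every $t$, one of (i) and (ii) applies at almost every point of $\cP$ on that row. Consider the proportion of vertical lozenges among $M$ consecutive positions at such a point. In the limit it has mean $\pi_3$ and variance at most $1/M$, because the limiting process on a row is either a discrete sine process or deterministic. Up to $O(\epsilon M)$, the value of $\epsilon H$ is the integral of this proportion along the row. By dominated convergence,
\[
\limsup_{\epsilon\to0}\,\mathbb E\Big|\epsilon H(s,t)-\int_0^s\pi_3(s',t)\,ds'\Big|\le lM^{-1/2}.
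\]
Let $M\to\infty$. As $\epsilon H$ is uniformly Lipschitz, (iii) follows.

Finally, at a boundary point of the liquid region inside $\cP$ two conjugate intersections merge. They do so away from $O$, which is the only possible singular point of $Q$. So $\ell(v)$ is tangent to $Q$.
\end{proof}

\section{Fluctuations}\label{secgff}

In this section the dents are again arbitrary.

\begin{lemma}\label{lemdiffeo}
The map $\zeta:\cL\to\HH$ is a diffeomorphism onto an open set. In the polygonal case it is onto.
\end{lemma}
\begin{proof}
The quotient of the two derivatives in \eqref{eqderiv} is not real for $W\in\HH$, so $\zeta$ is a local diffeomorphism. For $v\ne v'$ the measure $\nu_v-\nu_{v'}$ changes sign only twice. By Lemma \ref{lemsigns}, $f_v$ and $f_{v'}$ have no common zero in $\HH$, so $\zeta$ is injective.

Now consider the polygonal case. If $v\in\cT$ is not interior to $\cP$, then some $J_k$ carries no mass, and Lemma \ref{lemsigns} shows that $f_v$ has no zero in $\HH$. Hence the image of $\zeta$ is closed in $\HH$.

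It remains to find one liquid point. For $t=0$ the function $f=f_{(s,0)}$ does not depend on $s$. Counting as in Lemma \ref{lemcount} shows that it has a single simple zero $W_0$ between the first two blocks, and $f'(W_0)<0$. Choose $s$ with $x(s)=W_0$. As $t\to0$ we have
\[
t^{-1/2}f_{(s,t)}(W_0+t^{1/2}y)\to f'(W_0)y-1/y,
\]
and the limit has a zero in $\HH$.
\end{proof}

\begin{theorem}\label{thmgff}
Assume \eqref{eqP}. Let $\sigma_1,\ldots,\sigma_k$ be disjoint closed horizontal segments in $\cL$, and let $H_j$ be the increment of $H$ along $\sigma_j$. Then
\[
\lim_{\epsilon\to0}\mathbb E\prod_{j=1}^k(H_j-\mathbb EH_j)=\sum_{\text{pairings of }\{1,\ldots,k\}}\ \prod_{\text{pairs }\{i,j\}}C_{ij},
\]
where $C_{ij}$ is the double increment, along $\sigma_i$ and $\sigma_j$, of
\[
-\frac1{2\pi^2}\log\left|\frac{\zeta(v)-\zeta(v')}{\zeta(v)-\overline{\zeta(v')}}\right|.
\]
These are the moments of the increments of $\pi^{-1/2}$ times the Gaussian free field on $\HH$, pulled back by $\zeta$.
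\end{theorem}
\begin{proof}
Let $e=(w,b)$ be a vertical lozenge near $v\in\cL$, and let $\zeta_e$ be the critical point of $\Phi_b$ near $\zeta=\zeta(v)$. Let $\delta$ be the square root of $-1/f_v'(\zeta)$ which points along $\Gamma$. Then $i\delta$ points along $\Gamma'$. Put
\[
\phi_e=\frac{\sqrt{2\pi\epsilon}\,\delta}{2\pi i}\,\Phi_b(\zeta_e),\qquad
\psi_e=\frac{\sqrt{2\pi\epsilon}\,i\delta}{2\pi i}\,\Psi_w(\zeta_e).
\]
By \eqref{eqderiv}, $K(e)\Phi_b\Psi_w$ converges to $-\partial_sf_v$, whose value at $\zeta$ is $f_v'(\zeta)\,\partial_s\zeta$. Hence
\begin{equation}\label{eqphipsi}
K(e)\phi_e\psi_e=-\frac\epsilon{2\pi i}\,\partial_s\zeta+o(\epsilon).
\end{equation}

Now let $e$ and $e'$ converge to distinct liquid points $v$ and $v'$. Write $\zeta'=\zeta(v')$, which differs from $\zeta$ by Lemma \ref{lemdiffeo}. Let $b$ be the black triangle of $e$ and $w$ the white triangle of $e'$. We claim that
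\begin{equation}\label{eqfar}
K^{-1}(b,w)=2\re\left(\frac{\phi_e\psi_{e'}}{\zeta-\zeta'}+\frac{\phi_e\overline{\psi_{e'}}}{\zeta-\overline{\zeta'}}\right)+o(|\phi_e\psi_{e'}|).
\end{equation}
In \eqref{eqkernel} take the curve $\Gamma$ of $v$ and the curve $\Gamma'$ of $v'$. Perturb them so that they cross transversally, and not on the axis or at $\zeta$, $\zeta'$ or their conjugates. Laplace's method and \eqref{eqbound} show that the double integral has the asymptotics \eqref{eqfar}.

To bound the single integral we may assume, after passing to a subsequence, that one of the following two cases holds for all $\epsilon$.
\begin{itemize}
\item If $m_b\ge m_w$, we integrate over the part of $\Gamma'$ outside $\Gamma$. Let $J$ be the complement of the closure of $J_2(v)$ in the real projective line.
\item If $m_b<m_w$, we integrate over the part of $\Gamma'$ inside $\Gamma$. Let $J=J_2(v')$.
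\end{itemize}
In both cases the contour meets the axis only in $J$, the poles of $\Phi_b\Psi_w$ stay away from compact subsets of $J$, and the positive part of $\nu_v-\nu_{v'}$ is carried by $J$. The union of $J$ and the two open half planes is simply connected. So the single integral is a signed sum of integrals from $\overline\xi$ through $J$ to $\xi$, where $\xi$ runs over the crossing points in $\HH$. At such a point
\[
U_v(\xi)-U_{v'}(\xi)<U_v(\zeta)-U_{v'}(\zeta'),
\]
and by Lemma \ref{lempath} we can keep this inequality along the whole path. By \eqref{eqbound} the single integral is thus exponentially small compared with $|\phi_e\psi_{e'}|$. This proves \eqref{eqfar}. As the converging sequences were arbitrary, \eqref{eqphipsi} and \eqref{eqfar} are uniform on the segments.

By \eqref{eqkenyon}, the moment in question is the sum, over vertical lozenges $e_j=(w_j,b_j)$ on $\sigma_j$, of the determinant of $K(e_i)K^{-1}(b_i,w_j)$ with its diagonal replaced by zeros. Insert \eqref{eqfar} and expand. Each term contains, for each $j$, one of the factors $K\phi\psi$ and $K\phi\overline\psi$ at $e_j$, or the conjugate of one of them. These are $O(\epsilon)$, so the error terms add up to $o(1)$.

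The terms containing $K\phi\overline\psi$ or its conjugate also add up to $o(1)$. Indeed, when $e$ moves one step to the right, $\Psi_w(Z)$ is multiplied by $(Z-x_{a+m})/(Z-x_{a+1})$. The point $\zeta_e$ moves by $O(\epsilon)$, and within this distance $\Psi_w'/\Psi_w$ is bounded. So $\overline{\psi_e}/\psi_e$ is multiplied by $\overline\omega/\omega+o(1)$, where $\omega=(\zeta-\beta)/(\zeta-\alpha)$ is not real. Its averages over long blocks of consecutive lozenges are therefore small, while all other factors vary slowly.

By \eqref{eqphipsi} the remaining terms are Riemann sums for
\[
\int_{C_1}\cdots\int_{C_k}\det\left(\frac{1_{\{i\ne j\}}}{z_i-z_j}\right)\prod_{j=1}^k\frac{dz_j}{2\pi i},
\]
where $C_j$ is the chain $\overline{\zeta(\sigma_j)}-\zeta(\sigma_j)$. The determinant equals the sum over pairings of $\prod(z_i-z_j)^{-2}$, by \cite[Lemma 3.1]{K2}. Finally $(2\pi i)^{-2}\int_{C_i}\int_{C_j}(z-z')^{-2}dz\,dz'=C_{ij}$.
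\end{proof}

\section{The hexagon}\label{sechex}

For a hexagon, condition \eqref{eqP} also restricts the weights in the two forced triangles, which play no part in the measure. We now remove this restriction.

\begin{theorem}\label{thmhex}
Let $\cP$ be a hexagon, and suppose only that $u_1,u_2,u_3$ are distinct at every point of the closed hexagon. The six points of the cubic which stay fixed along its sides lie on an irreducible conic $Q$, and all conclusions of Theorem \ref{thmmain} hold.
\end{theorem}
\begin{proof}
The model and statements (i) and (ii) are invariant under the lattice symmetries which permute $u_1,u_2,u_3$, and (iii) follows from (i) and (ii). At least one of the three points lies on $\RR/\ZZ$, so we may assume that $\kappa_3$ is real. Then $X$ is a M\"obius transform of $\wp(u+\kappa_3/2)$.

Let the blocks be $[0,A]$ and $[B,l]$, so that $s\le B$ and $s+t\ge A$ on the hexagon. Put
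\[
z(s)=\re\big(u_1(s)+\kappa_3/2\big),\qquad z_*=3\kappa_3/2,
\]
and write $\|z\|$ for the distance from $z$ to $\ZZ$. As $u_1\ne u_2$, we can choose the representatives so that $0<z(s)+z(s+t)<1$ on the hexagon. At the left and right vertices this gives
\begin{equation}\label{eqfold}
\|z(s)\|<z(A)\quad(s<A),\qquad\|z(s)\|>z(B)\quad(s>B).
\end{equation}
We normalize $X$ so that it is finite on the real points of $E$ and $x(s)$ is an increasing function of $\|z(s)\|$. There are two cases.

If $u_1$ and $u_2$ lie on the second circle, then the ranges of $x$ and $c$ lie in disjoint arcs. We place the range of $c$ on the right.

Otherwise $c(t)$ is the same increasing function of $\|z_*+t\|$. On the top side $z(s)\ne\|z_*\|$. After a reflection we may assume that $z(s)<\|z_*\|$ there, and we take $0<z_*<1$. Since $u_3\ne u_1$ and $u_3\ne u_2$, the top right and bottom right vertices give $z(B)<z_*$ and $z(l)+z_*+n<1$. It follows that
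\begin{equation}\label{eqoverlap}
z_*+t>\max(z(s+t),z(B)),\qquad z(l)<z_*+n<1-z(l)
\end{equation}
on the hexagon. In particular $z(l)<\frac12$.

In both cases $\alpha<\beta<\gamma$ in the interior, so the second half of Lemma \ref{lemproj} holds on the hexagon. The forced white triangles have no neighbours in the hexagon, so $K$ is block triangular. Thus \eqref{eqkernel} gives the inverse of the Kasteleyn matrix of the hexagon, by continuity also if some parameters coincide. Moreover the five zeros of $T$ still have distinct images under $X$.

We replace the intervals $J_k$ by
\begin{gather*}
G_1=x([0,\min(s,A)]),\qquad G_2=x([\max(s,A),\min(s+t,B)]),\\
G_3=x([\max(s+t,B),l]),\qquad G_4=c([t,n]).
\end{gather*}
The zeros of $\Phi_b$ accumulate on $G_1$ and $G_3$, and its poles on $G_2$ and $G_4$. By \eqref{eqfold}, the first three intervals follow each other in this order, and every interior point of $G_2$ separates the left nodes from the right nodes. By \eqref{eqoverlap}, $G_4$ lies to the right of $G_2$. If $G_3$ and $G_4$ are disjoint, the proofs of Sections \ref{seccrit} and \ref{seclim} apply as they stand.

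By \eqref{eqoverlap}, these two intervals can meet only in the second case, and only if $z_*+t\le z(l)$. Their intersection $I$ then corresponds to $[z_*+t,z(l)]$. It is covered once by each of the two measures, with the same density, so they cancel on it. Hence $\nu_v$ is still supported on four intervals of alternating signs, of which the last two are separated by $I$. We exclude the line $z_*+t=z(l)$ from the generic points. The paths of Lemma \ref{lempath} can be made to end at interior points of these four intervals. Then $\Gamma$ passes to the left of $G_4$ and $\Gamma'$ to the right of $G_3$, as Proposition \ref{propkernel} requires.

It only remains to check that a real saddle cannot lie in $I$. The mass of the third interval exceeds the absolute mass of the second by
\[
z_*+t-z(s+t)-z(B)+\max(z(s),z(A))\ \ge\ z_*-z(B)\ >\ 0,
\]
and the third interval lies between the second and $I$. So together they contribute positively to $f_v$ on $I$. The first interval is positive and lies to the left of $I$, and the fourth is negative and lies to the right. They contribute positively too, so $f_v>0$ on $I$.
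\end{proof}

\section{Biorthogonal ensembles and degenerations}

On a horizontal line of the hexagon, consider the segments which are not covered by a vertical lozenge. By \cite{Be} they form a determinantal process whose kernel is built from the discrete elliptic biorthogonal functions. Restricting Theorem \ref{thmhex} to one line gives the large degree limit of these ensembles.

\begin{corollary}
Under the hypothesis of Theorem \ref{thmhex}, the elliptic biorthogonal ensemble converges, near every $v$ for which $\ell(v)$ meets $Q$ in a non-real point, to the discrete sine process of density $1-\pi_3(v)$. Near almost every other point it is empty or fully packed in the limit.
\end{corollary}

Proposition \ref{propkernel} is an algebraic identity in arbitrary parameters $x_i$ and $c_k$, so it also survives degeneration. Let all $c_k$ tend to infinity. The choices
\[
x_i=q^i+\kappa q^{-i},\qquad x_i=q^i,\qquad x_i=i
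\]
then give the $q$-Racah weights, the weights $q^{\text{volume}}$ and the uniform measure. They correspond to a cubic which has broken into a conic and a line, a triangle, and three concurrent lines. In the last case the map $v\mapsto\ell(v)$ is projective linear, and the dual conic is the inscribed ellipse of \cite{CLP}.

\end{document}
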